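\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}

\newcommand{\cd}{\mathcal{D}}
\newcommand{\ca}{\mathcal{A}}
\newcommand{\bsx}{\boldsymbol{x}}
\newcommand{\bsz}{\boldsymbol{z}}
\newcommand{\e}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\real}{\mathbb{R}}
\newcommand{\ult}{\underline\tau}
\newcommand{\ag}{\operatorname{ag}}
\newcommand{\eps}{\varepsilon}

\title{The cost of a variance component: optimal generalized Sobol' indices
and asymptotically perfect covering codes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Owen (2012) estimates an ANOVA variance component of order $k$ without
bias from $2^{\lfloor k/2\rfloor}+2^{\lceil k/2\rceil}$ function
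evaluations per replicate. We find the least possible number, up to a
factor $1+o(1)$ as $k\to\infty$. For designs that mix $r$ independent
input vectors it is $\sqrt{2r/(r-1)}\,2^{k/2}$ if the component leaves
out some variable. For the highest order component and for superset
importance it is $\sqrt2\,2^{k/2}$, and two input vectors suffice.
The lower bounds hold for nonquadratic estimators too. The upper bounds
come from a new covering of $\F_2^k$ by pairwise sums. It shows that the
best binary linear codes of covering radius two have density tending
to~$1$, where the best previous bound was about $1.27$.
\end{abstract}

\section{Introduction}

A generalized Sobol' index, or GSI, combines products of values of a
function at random points that have some coordinates in common. Each
product estimates a Sobol' index, namely the one for the set of shared
coordinates. A variance component of order $k$ is an alternating sum of
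$2^k$ such indices. Because $N$ evaluations supply about $N^2/2$
products, far fewer than $2^k$ evaluations are needed.
\citet[Theorem 3]{owen:gsi} splits the $k$ variables into two groups and
obtains a bilinear estimator of cost
$2^{\lfloor k/2\rfloor}+2^{\lceil k/2\rceil}$. His Theorem 4 gives
superset importance for one evaluation less.

Those estimators leave about half of the available products unused.
To see that this can matter, take a function of five variables and the
interaction among the first four. The bilinear estimator costs $8$.
Now draw independent points $\bsx$ and $\bsz$, and fill the first four
coordinates from $\bsx$ or $\bsz$ according to the patterns
\[
0000,\quad 0000,\quad 1000,\quad 0100,\quad 0010,\quad 0001,\quad 1111.
\]
Give each of these $7$ points its own independent fifth coordinate.
Every subset of $\{1,2,3,4\}$ is then the set of shared coordinates of
some pair, so $7$ evaluations are enough.

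This example rests on a small perfect code, and perfect codes of the
required kind do not exist for larger $k$. We show that nevertheless, for
large $k$, all but a vanishing fraction of the pairs can be put to use.
That determines the asymptotic cost of a variance component for every
number of independent input vectors and for both parities of $k$.
It also settles an open question on linear covering codes.

Section~\ref{sec:back} sets up notation and describes what was known
about the coding problem. Section~\ref{sec:cost} characterizes the
designs that admit an unbiased estimator and derives lower bounds.
Section~\ref{sec:cover} contains the construction.
Section~\ref{sec:main} turns it into GSIs and proves the main result,
Theorem~\ref{thm:main}. Section~\ref{sec:compare} compares the new costs
with earlier ones, and Section~\ref{sec:conc} lists what remains open.

\section{Background and notation}\label{sec:back}

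Write $\cd=\{1,\dots,d\}$. A function $f\in L^2[0,1]^d$ has an orthogonal
ANOVA decomposition $f=\sum_{u\subseteq\cd}f_u$ \citep{hoef}. Its mean
is $\mu=f_\varnothing$ and its variance components are
$\sigma^2_u=\int f_u^2$ for $u\ne\varnothing$, with
$\sigma^2_\varnothing=0$.

\subsection{Sobol' indices and designs}

The lower index of \citet{sobol} is
$\ult^2_u=\sum_{v\subseteq u}\sigma^2_v$, and the superset importance of
$w$ is $\Upsilon^2_w=\sum_{v\supseteq w}\sigma^2_v$ \citep{liu}.
Note that $\Upsilon^2_\cd=\sigma^2_\cd$. Put $M_u=\mu^2+\ult^2_u$.
For $w\ne\varnothing$, inclusion and exclusion gives
\begin{equation}\label{eq:moeb}
\sigma^2_w=\sum_{v\subseteq w}(-1)^{|v|}M_{w-v},
\qquad
\Upsilon^2_w=\sum_{v\subseteq w}(-1)^{|v|}M_{\cd-v}.
\end{equation}

Let $\bsx^{(1)},\dots,\bsx^{(r)}$ be independent uniform points of
$[0,1]^d$, where $r\ge2$. We call them base points. A word
$a\in\{1,\dots,r\}^d$ specifies the hybrid point $\bsx^a$ whose $j$th
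coordinate is $x_j^{(a_j)}$. The agreement set of two words is
$\ag(a,b)=\{j:a_j=b_j\}$. Given their shared coordinates, $\bsx^a$ and
$\bsx^b$ are independent, and so
\begin{equation}\label{eq:cross}
\e\bigl(f(\bsx^a)f(\bsx^b)\bigr)=M_{\ag(a,b)}.
\end{equation}
For $r=2$ this is Theorem 2 of \citet{owen:gsi}.

\begin{definition}
A design is a nonempty set $\ca$ of words. A GSI on $\ca$ is a quadratic
form $\sum_{a,b\in\ca}\Omega_{ab}f(\bsx^a)f(\bsx^b)$ with constant
coefficients. The cost $C_r(\theta)$ of a target $\theta=\sum_uc_uM_u$ is
the least size of a design $\ca\subseteq\{1,\dots,r\}^d$ carrying a GSI
with expectation $\theta$ for every $f\in L^2[0,1]^d$.
\end{definition}

In practice one averages independent replicates of the GSI. Following
\citet{owen:gsi}, we call it a contrast if $\sum_{a,b}\Omega_{ab}=0$ and
bilinear if $\Omega$ has rank one. That paper takes $r=2$, as does
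\citet{salt}, who also uses one evaluation in many products.
Three base points appear in \citet{owen:small}.

\subsection{Related problems in coding theory}\label{sec:codes}

Vector spaces below are finite and over $\F_2$. For subsets $P$ and $Q$
of such a space, $P+Q=\{p+q:p\in P,\ q\in Q\}$. We write $P\oplus Q$ when
these $|P||Q|$ sums are distinct.

Let $\beta(k)$ be the least size of a set $S$ with $S+S=\F_2^k$.
Translating $S$ does not change $S+S$, so we may assume $0\in S$. The
other elements are then the columns of a parity check matrix for a code
of covering radius at most two. Thus $\ell(k)=\beta(k)-1$ is the least
length of such a linear code with redundancy $k$. Its covering density is
\begin{equation}\label{eq:dens}
2^{-k}\Bigl(1+\ell(k)+\tbinom{\ell(k)}2\Bigr)\ge1.
\end{equation}
Whether the lower limit of \eqref{eq:dens} equals $1$ has been an open
question; see Problem 40 of \citet{green}, where this limit is called
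$f(2)$, and \citet{wu}. For nonlinear codes, density approaching $1$
along a sequence of lengths was obtained by \citet{struik}.

For linear codes the bound $1.4238$ of \citet{ddl} stood for about thirty
years. The current record is $2601/2048\doteq1.27002$
\citep{wu,dmpw}. It comes from $\beta(k)\le\frac{51}{32}2^{k/2}$ for even
$k\ge28$. For odd $k\ge3$, \citet{gdt} give
$\beta(k)\le5\cdot2^{(k-3)/2}$.

We use one result from this literature. It concerns radius one, and the
sets in it need not be linear.

\begin{theorem}[\citealp{kp}]\label{thm:kp}
As $N\to\infty$ through all integers, there are sets $K\subseteq\F_2^N$
of size $(1+o(1))2^N/(N+1)$ such that every vector of $\F_2^N$ differs
from some element of $K$ in at most one coordinate.
\end{theorem}

\section{Lower bounds on cost}\label{sec:cost}

By \eqref{eq:cross}, a design can estimate $\theta$ if it contains the
right agreement sets. The converse holds as well, even when the function
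values may be combined in a way that is not quadratic.

\begin{proposition}\label{prop:char}
For a design $\ca$ and $\theta=\sum_uc_uM_u$, the following are equivalent.
\begin{enumerate}
\item[(a)] Every $u$ with $c_u\ne0$ equals $\ag(a,b)$ for some $a,b\in\ca$.
\item[(b)] Some GSI on $\ca$ has expectation $\theta$ for all $f\in L^2[0,1]^d$.
\item[(c)] Some Borel function $T:\real^\ca\to\real$, bounded on bounded
sets, satisfies $\e\,T\bigl((f(\bsx^a))_{a\in\ca}\bigr)=\theta(f)$ for all
bounded measurable $f$.
\end{enumerate}
\end{proposition}

\begin{proof}
Equation \eqref{eq:cross} shows that (a) implies (b), and (b) clearly
implies (c). Assume (c). Fix a symmetric $C^\infty$ probability density
supported in $[-1,1]$. Let $\widetilde T(y)=\e\,T(y+\eta)$, where $\eta$
has independent components with that density. Then $\widetilde T$ is
$C^\infty$.

Cut $[0,1]^d$ into $q^d$ equal cubes. Let $\eta_q$ be the random step
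function whose values on the cubes are independent draws from the same
density, independent of the base points. Let $g$ be bounded and
$t\in\real$. Since $\theta$ is a quadratic form in $f$ and $\eta_q$ is
symmetrically distributed,
$\e\,\theta(tg+\eta_q)=t^2\theta(g)+\e\,\theta(\eta_q)$.
Applying (c) conditionally on $\eta_q$ gives
\[
\e\,T\bigl((tg(\bsx^a)+\eta_q(\bsx^a))_a\bigr)
-\e\,T\bigl((\eta_q(\bsx^a))_a\bigr)=t^2\theta(g).
\]
Distinct words give points in the same cube with probability at most
$1/q$. Letting $q\to\infty$ we find
$\e\,\widetilde T\bigl((tg(\bsx^a))_a\bigr)-\widetilde T(0)=t^2\theta(g)$.
Two derivatives at $t=0$ yield
\[
\theta(g)=\sum_{a,b\in\ca}\Omega_{ab}M_{\ag(a,b)}(g),
\]
where $\Omega$ is half the Hessian of $\widetilde T$ at $0$.

For $g=\prod_{j\in v}\operatorname{sign}(x_j-1/2)$ we have
$M_u(g)=1_{v\subseteq u}$. This array is triangular with unit diagonal,
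so the $M_u$ are linearly independent on bounded functions. Hence $c_u$
is the sum of $\Omega_{ab}$ over pairs with $\ag(a,b)=u$, and (a) follows.
\end{proof}

Counting pairs now gives the lower bounds. They involve the constants
\[
\kappa_r=\sqrt{\frac{2r}{r-1}},
\]
which decrease from $\kappa_2=2$ to the limit $\sqrt2$.

\begin{proposition}\label{prop:lower}
Let $r\ge2$ and $|w|=k\ge1$. Then $C_r(\Upsilon^2_w)\ge\sqrt2\,2^{k/2}$.
If $w\ne\cd$, then $C_r(\sigma^2_w)\ge\kappa_r2^{k/2}$.
\end{proposition}

\begin{proof}
Let the design have $N$ words. By \eqref{eq:moeb} and
Proposition~\ref{prop:char}, estimating $\Upsilon^2_w$ requires $2^k-1$
agreement sets other than $\cd$. So $N\ge2$ and $\binom N2\ge2^k-1$,
whence $N^2\ge2^{k+1}$.

Estimating $\sigma^2_w$ requires all $2^k$ subsets of $w$. Fix
$j\notin w$ and let $N_i$ count the words with $a_j=i$. A pair whose
agreement set lies in $w$ must differ at $j$. Therefore
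$2^k\le\frac12(N^2-\sum_iN_i^2)\le\frac12(1-1/r)N^2$.
\end{proof}

In particular, Owen's cost $2^{k/2+1}$ is exactly optimal when $r=2$,
$w\ne\cd$ and $k$ is even.

\section{Covering by pairwise sums}\label{sec:cover}

To match Proposition~\ref{prop:lower} we need points whose pairwise sums
cover $\F_2^k$ with almost no repetition. We first solve a relaxed
problem, in which points are replaced by affine subspaces. Different
pairs must then have disjoint sumsets, but within one pair a sum may be
repeated many times. A second step removes that repetition. A third step
deals with the parity of $k$ and with the number of base points.

\subsection{One region for each pair}

To illustrate the first step, consider the four points $(\xi,\zeta)$ of
$\F_2^2$. Their six pairs have only three different sums. Appending the
coordinate $\xi\zeta$ makes all six sums different. Over a larger field
the same coordinate, a standard perfect nonlinear function
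\citep{nyberg}, separates two pairs with equal sums unless all four
points are on a line. The remaining coincidences can be resolved within
each line, using coordinates that are left free at points off that line.
A pair lies on only one line, so the coordinates for the other lines do
not shrink its sumset.

\begin{lemma}\label{lem:regions}
Let $m$ be a power of two and $n=2^m$. There are a vector space $W$, a
subspace $W_0$ of codimension $m$, and affine subspaces $A_1,\dots,A_n$
of $W$, such that the sets $A_s+A_t$ for $s<t$ all have codimension
$2m-1$ and partition $W\setminus W_0$.
\end{lemma}

\begin{proof}
By a test on a space $G$ we mean an $\F_2$-valued function defined on a
subset of $G$. We claim that a space $G$ of dimension $m$ has a finite
list of tests such that
\begin{enumerate}
\item[(i)] for any two distinct points, exactly $m-1$ tests are defined at both;
\item[(ii)] for any four distinct points with sum $0$, some test is defined
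at all four and its four values have sum $1$.
\end{enumerate}

For $m=1$ the empty list works. For $m\ge2$ put $q=2^{m/2}$ and identify
$G$ with the plane $\F_q^2$. Begin the list with the $m/2$ binary
coordinates of the map $(\xi,\zeta)\mapsto\xi\zeta$, defined on all of
$G$. Then, for every affine $\F_q$-line, fix a parametrization
$\lambda\mapsto p+\lambda p'$ by $\F_q$. Use it to carry over to that
line the list for $\F_q$ given by induction. These tests are undefined
off the line.

Two distinct points lie on exactly one line, so they share
$m/2+(m/2-1)$ tests. This is (i). Four distinct points with sum $0$ have
the form $s$, $s+v$, $s+v'$, $s+v+v'$. Their values of $\xi\zeta$ add up
to $v_1v_2'+v_2v_1'$. If this is nonzero, one of the first $m/2$ tests
gives (ii). If it is zero, $v$ and $v'$ are proportional over $\F_q$, and
the four points are on one line. Their parameters are distinct with sum
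$0$, so a test on that line gives (ii). The claim is proved.

Let $J$ index the tests, and label the $n$ affine subspaces by $s\in G$.
Put $W=G\times\F_2^J$, $W_0=\{0\}\times\F_2^J$ and
\[
A_s=\{(s,z): z_\chi=\chi(s)\text{ for each test $\chi$ defined at $s$}\}.
\]
A coordinate that is free in $A_s$ or in $A_t$ is free in their sum. Thus
\[
A_s+A_t=\{(s+t,z): z_\chi=\chi(s)+\chi(t)
\text{ for each $\chi$ defined at both $s$ and $t$}\}.
\]
For $s\ne t$, property (i) shows that this set fills a fraction
$2^{-(m-1)}$ of $\{s+t\}\times\F_2^J$, and has codimension $2m-1$ in $W$.
Each nonzero $g\in G$ is the sum of exactly $2^{m-1}$ unordered pairs,
no two of which share a point. By (ii) the corresponding sets $A_s+A_t$
are disjoint. They therefore partition $\{g\}\times\F_2^J$.
\end{proof}

\subsection{Removing repeated sums}

The sets $A_s$ are much too large to use directly. We thin them out
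after adding many new coordinates. The starting point is the family of
subspaces $\{(x,\lambda x):x\in\F_{2^L}\}$, any two of which are
complementary. These underlie the concatenating constructions of
\citet{davydov}. Here we pass to a quotient in which any two of them meet
in a small subspace, and we use that intersection to supply the
directions of $A_s+A_t$.

\begin{lemma}\label{lem:thin}
Let $n\ge2$ and let $H_1,\dots,H_n$ be subspaces of a vector space $W$
such that $H_s+H_t$ has codimension $c$ for all $s\ne t$. For every
sufficiently large $L$ there are a space $U$ with $\dim(W\times U)=2L+c$
and $L$-dimensional subspaces $V_1,\dots,V_n$ of $W\times U$ such that
\[
V_s\oplus V_t=(H_s+H_t)\times U\qquad\text{for all }s\ne t.
\]
\end{lemma}

\begin{proof}
Put $\delta=\dim W-c$ and suppose that $2^L>n^2+n2^{\delta(n-1)}$. Let
$F=\F_{2^L}$ and let $E$ be an $\F_2$-subspace of $F$ of dimension
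$\delta$. We first find distinct $\lambda_1,\dots,\lambda_n\in F$ such
that, for each fixed $s$, the sum of the $n-1$ subspaces
\[
Z_{st}=Z_{ts}=(\lambda_s+\lambda_t)^{-1}E,\qquad t\ne s,
\]
is direct.

Choose the $\lambda_s$ independently and uniformly. Two of them coincide
with probability at most $n^22^{-L}$. If they are distinct and the sum
for $s$ is not direct, then
\begin{equation}\label{eq:rel}
\sum_{t\ne s}\frac{e_t}{\lambda_s+\lambda_t}=0
\end{equation}
for some nonzero $(e_t)\in E^{n-1}$. Fix $s$ and $(e_t)$, and pick $t$
with $e_t\ne0$. Given the other $\lambda$'s, at most one value of
$\lambda_t$ satisfies \eqref{eq:rel}. The total probability of failure is
thus at most $(n^2+n2^{\delta(n-1)})2^{-L}<1$, and a good choice exists.

For each $s<t$ choose a linear isomorphism from $Z_{st}$ onto $H_s+H_t$.
Both spaces have dimension $\delta$. By splitting the images of a basis,
write this isomorphism as $\varphi_{st}+\varphi_{ts}$, with linear maps
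$\varphi_{st}:Z_{st}\to H_s$ and $\varphi_{ts}:Z_{st}\to H_t$. Because
the sum of the $Z_{st}$ over $t\ne s$ is direct, there is a single linear
map $\varphi_s:F\to H_s$ that agrees with $\varphi_{st}$ on $Z_{st}$ for
every $t\ne s$. Define
\[
U=F\times(F/E),\qquad
V_s=\bigl\{(\varphi_s(x),\,x,\,\lambda_sx+E):x\in F\bigr\}.
\]
Then $\dim U=2L-\delta$, so $\dim(W\times U)=2L+c$, and $\dim V_s=L$.

A common element of $V_s$ and $V_t$ comes from the same $x$ in both. Its
last component shows that $x\in Z_{st}$. Its first component then shows
that $(\varphi_{st}+\varphi_{ts})(x)=0$, so $x=0$. Hence $V_s+V_t$ is
direct, of dimension $2L$. It lies in $(H_s+H_t)\times U$, which also has
dimension $2L$.
\end{proof}

These two lemmas already settle the density question of
Section~\ref{sec:codes}. Write $A_s=o_s+H_s$ and take $c=2m-1$, so that
$k=2L+2m-1$. The $n$ cosets $(o_s,0)+V_s$ contain $2^{m+L}=\sqrt2\,2^{k/2}$
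points. Their sums cover everything outside $W_0\times U$. That subspace
has dimension $k-m$, and it is the sum of two subspaces with at most
$3\cdot2^{(k-m)/2}$ points in all. So
$\beta(k)\le(\sqrt2+3\cdot2^{-m/2})2^{k/2}$ for all large odd $k$, and
$m$ can be as large as we like.

\subsection{Parity and base points}

For a component with $w\ne\cd$, the points must be sorted into $r$
classes, one for each base point, and only sums from different classes
count. We also want even $k$. Both needs are met by a two-sided covering
derived from Theorem~\ref{thm:kp}.

\begin{lemma}\label{lem:twosided}
Let $r\ge2$ and $\eps>0$. There is an even $\nu$, and there is also an
odd $\nu$, for which $\F_2^\nu$ has nonempty subsets
$X_1,\dots,X_r,Y_1,\dots,Y_r$, each of size at most
$(1+\eps)2^{\nu/2}/\sqrt{r(r-1)}$, with
\[
\bigcup_{i\ne j}(X_i+Y_j)=\F_2^\nu.
\]
\end{lemma}

\begin{proof}
Let $e\to\infty$ through integers of the desired parity. Put
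\[
\rho=\sqrt{r(r-1)},\qquad b=\lceil2^{e/2}/\rho\rceil,\qquad N=(r-1)b-1,
\]
and take $K\subseteq\F_2^N$ from Theorem~\ref{thm:kp}. Split a basis of
$\F_2^{rb}$ into sets $B_1,\dots,B_r$ of size $b$. For each $j$ let
$\pi_j:\F_2^{rb}\to\F_2^N$ be a linear map that sends the $N+1$ basis
vectors outside $B_j$ onto the $N+1$ vectors of weight at most one. Put
$K_j=\pi_j^{-1}(K)$. Since $\pi_j$ is surjective and $K$ has covering
radius at most one,
\[
|K_j|=(1+o(1))\frac{2^{rb}}{(r-1)b}
\qquad\text{and}\qquad
\bigcup_{i:\,i\ne j}(B_i+K_j)=\F_2^{rb}.
\]

Partition $\F_2^b$ into sets $T_1,\dots,T_r$ whose sizes differ by at
most one. Let $p=(r+1)b-e$, which is positive for large $e$. In
$\F_2^{rb}\times\F_2^b\times\F_2^p$ define
\[
X_i=B_i\times\{0\}\times\F_2^p,\qquad Y_j=K_j\times T_j\times\{0\}.
\]
For fixed $j$, the sets $X_i+Y_j$ with $i\ne j$ cover all vectors whose
middle component is in $T_j$. So the whole space is covered. Its
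dimension is $\nu=2p+e$, which has the parity of $e$. Finally
\[
|X_i|=b2^p
\qquad\text{and}\qquad
|Y_j|=(1+o(1))\frac{2^{p+e}}{\rho^2b},
\]
and both are $(1+o(1))2^{\nu/2}/\rho$.
\end{proof}

We now give every pair in Lemma~\ref{lem:regions} its own copy of this
covering, and then apply Lemma~\ref{lem:thin}.

\begin{theorem}\label{thm:cover}
For $r\ge2$ and $\eps>0$ there are $k_0$ and $R$ with the following
property. For every $k\ge k_0$ there are sets
$S_1,\dots,S_r\subseteq\F_2^k$ with
\[
\sum_{i=1}^r|S_i|\le(1+\eps)\kappa_r2^{k/2},
\]
and a partition of $\F_2^k$ into at most $R$ sets $P\oplus Q$, in each of
which $P\subseteq S_i$ and $Q\subseteq S_j$ for some $i\ne j$.
\end{theorem}

\begin{proof}
It is enough to treat each parity of $k$ separately. Choose a power of
two $m$ with $3\cdot2^{-m/2}\le\eps/2$. Take $n$, $W$, $W_0$ and
$A_s=o_s+H_s$ from Lemma~\ref{lem:regions}, where $H_s$ is a linear
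subspace. Apply Lemma~\ref{lem:twosided} with $\eps/2$, choosing $\nu$ so
that $k-\nu$ is odd. Let $h$ be the largest size among the $X_i$ and
$Y_i$. List their elements as $x_{i\alpha}$ and $y_{i\alpha}$ for
$1\le\alpha\le h$, with repetition if necessary. These choices depend on
$k$ only through its parity.

Let $\Gamma$ be a product of $\binom n2$ copies of $\F_2^\nu$, with one
block $\gamma_{\{s,t\}}$ for each pair $\{s,t\}$. Let $\Gamma_s$ be the
subspace on which every block whose pair contains $s$ vanishes. For
$s\ne t$,
\[
\Gamma_s+\Gamma_t=\{\gamma\in\Gamma:\gamma_{\{s,t\}}=0\}.
\]
So the pairwise sums of the subspaces $H_s\times\Gamma_s$ have codimension
$c=2m-1+\nu$ in $W\times\Gamma$. For large $k$ we may apply
Lemma~\ref{lem:thin} to them with the integer $L=(k-c)/2$. This gives $U$
and $V_1,\dots,V_n$, and we identify $W\times\Gamma\times U$ with $\F_2^k$.

Let $\gamma(s,i,\alpha)\in\Gamma$ have $x_{i\alpha}$ in the blocks
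$\{s,t\}$ with $t>s$, have $y_{i\alpha}$ in the blocks $\{s,t\}$ with
$t<s$, and vanish elsewhere. Define the cosets
\[
P(s,i,\alpha)=\bigl(o_s,\gamma(s,i,\alpha),0\bigr)+V_s.
\]
For $s<t$, Lemma~\ref{lem:thin} gives
\begin{equation}\label{eq:cell}
P(s,i,\alpha)\oplus P(t,j,\alpha')
=(A_s+A_t)\times\{\gamma:\gamma_{\{s,t\}}=x_{i\alpha}+y_{j\alpha'}\}\times U.
\end{equation}
For each $z\in\F_2^\nu$ select one representation
$z=x_{i\alpha}+y_{j\alpha'}$ with $i\ne j$. As $z$ varies, the selected
sets \eqref{eq:cell} partition $(A_s+A_t)\times\Gamma\times U$. As $s<t$
vary too, they partition $(W\setminus W_0)\times\Gamma\times U$. What is
left is a subspace of dimension $k-m$. Write it as $P_0\oplus Q_0$ for
subspaces whose dimensions differ by at most one. The resulting partition
of $\F_2^k$ has $\binom n22^\nu+1$ parts.

Let $S_i$ be the union of $P(s,i,\alpha)$ over $s$ and $\alpha$, with
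$P_0$ adjoined to $S_1$ and $Q_0$ adjoined to $S_2$. Since
$n2^L=\sqrt2\,2^{(k-\nu)/2}$,
\begin{align*}
\sum_i|S_i|&\le rhn2^L+3\cdot2^{(k-m)/2}\\
&\le\biggl(\Bigl(1+\frac\eps2\Bigr)\frac{\sqrt2\,r}{\sqrt{r(r-1)}}
+\frac\eps2\biggr)2^{k/2}
\le(1+\eps)\kappa_r2^{k/2}.\qedhere
\end{align*}
\end{proof}

\begin{corollary}\label{cor:codes}
As $k\to\infty$ through all integers, $\ell(k)=(\sqrt2+o(1))2^{k/2}$.
Equivalently, the density \eqref{eq:dens} tends to $1$.
\end{corollary}

\begin{proof}
The set $S=\bigcup_iS_i$ has $S+S=\F_2^k$. Thus
$\limsup_k\beta(k)2^{-k/2}\le\kappa_r$ for every $r$, and
$\kappa_r\to\sqrt2$. The matching lower bound is \eqref{eq:dens}.
\end{proof}

\section{Optimal GSIs for variance components}\label{sec:main}

Each part $P\oplus Q$ in Theorem~\ref{thm:cover} corresponds to one
bilinear term. The estimators therefore have low rank, and the $2^k$
products never need to be formed one at a time.

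\begin{theorem}\label{thm:main}
Fix $r\ge2$. As $k=|w|\to\infty$, uniformly in $d$,
\begin{align}
C_r(\sigma^2_w)&=\biggl(\sqrt{\frac{2r}{r-1}}+o(1)\biggr)2^{k/2}
&&\text{for }w\ne\cd,\label{eq:main1}\\
C_r(\Upsilon^2_w)&=\bigl(\sqrt2+o(1)\bigr)2^{k/2}
&&\text{for }w\subseteq\cd.\label{eq:main2}
\end{align}
The second formula includes $\sigma^2_\cd=\Upsilon^2_\cd$. For every
$\eps>0$ and all large $k$, a cost within a factor $1+\eps$ of the minimum
is attained by a contrast that is a sum of bilinear GSIs, whose number is
bounded in terms of $r$ and $\eps$ alone.
\end{theorem}

\begin{proof}
The lower bounds are Proposition~\ref{prop:lower}. For the upper bounds,
index the coordinates of $\F_2^k$ by $w$, and let $|y|$ be the number of
ones in $y$. Let $a(y,i)$ be the word with letter $i$ outside $w$, whose
letter at $l\in w$ is $1$ if $y_l=0$ and $2$ if $y_l=1$. If
$v\subseteq w$ is the support of $y+y'$, then
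$(-1)^{|y|+|y'|}=(-1)^{|v|}$ and
\[
\ag\bigl(a(y,i),a(y',j)\bigr)=
\begin{cases}
w-v,&i\ne j,\\
\cd-v,&i=j.
\end{cases}
\]
Take the partition from Theorem~\ref{thm:cover}. To each part
$P\oplus Q$, with its classes $i\ne j$, attach the bilinear GSI
\begin{equation}\label{eq:est}
\biggl(\,\sum_{y\in P}(-1)^{|y|}f\bigl(\bsx^{a(y,i)}\bigr)\biggr)
\biggl(\,\sum_{y'\in Q}(-1)^{|y'|}f\bigl(\bsx^{a(y',j)}\bigr)\biggr),
\end{equation}
and add these over all parts. Every $v\subseteq w$ arises from exactly
one product, with sign $(-1)^{|v|}$. So the sum is a contrast, and by
\eqref{eq:cross} and \eqref{eq:moeb} its expectation is $\sigma^2_w$.
It uses at most $\sum_i|S_i|\le(1+\eps)\kappa_r2^{k/2}$ evaluations.
This proves \eqref{eq:main1}.

For \eqref{eq:main2}, apply Theorem~\ref{thm:cover} with $r'$ and $\eps'$
chosen so that $(1+\eps')\kappa_{r'}\le(1+\eps)\sqrt2$. In \eqref{eq:est}
use the words $a(y,1)$ and $a(y',1)$, whatever the classes of $P$ and $Q$
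may be. Only two base points now occur. The expectation of the sum is
$\sum_{v\subseteq w}(-1)^{|v|}M_{\cd-v}=\Upsilon^2_w$, and the cost is at
most $(1+\eps)\sqrt2\,2^{k/2}$.
\end{proof}

If the number of base points is unrestricted, then \eqref{eq:main1} and
Proposition~\ref{prop:lower} give
$\min_rC_r(\sigma^2_w)=(\sqrt2+o(1))2^{k/2}$ for $w\ne\cd$ as well.

A design for $\sigma^2_w$ has every subset of $w$ as an agreement set, so
it also estimates every $\sigma^2_u$ with $u\subseteq w$. Taking $w=\cd$,
all of the variance components and Sobol' indices of $f$ can be estimated
together from $(\sqrt2+o(1))2^{d/2}$ evaluations per replicate, and the
constant $\sqrt2$ cannot be lowered.

\section{Comparisons}\label{sec:compare}

Table~\ref{tab:const} collects the leading constants. The middle columns
show what the codes of Section~\ref{sec:codes} give when they are used as
designs. A set with $S+S=\F_2^k$ estimates $\Upsilon^2_w$ at cost $|S|$.
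With fresh coordinates outside $w$ it estimates $\sigma^2_w$ at cost
$|S|+1$, as in the introduction.

\begin{table}[ht]
\centering
\begin{tabular}{lccccc}
\toprule
&\multicolumn{2}{c}{Owen's bilinear}&\multicolumn{2}{c}{Earlier codes}&Optimal\\
Target&even $k$&odd $k$&even $k$&odd $k$&all $k$\\
\midrule
$\sigma^2_w$, $r=2$&2&2.121&&&2\\
$\sigma^2_w$, $r=3$&2&2.121&&&1.732\\
$\sigma^2_w$, $r$ unrestricted&2&2.121&1.594&1.768&1.414\\
$\Upsilon^2_w$ or $\sigma^2_\cd$, $r=2$&2&2.121&1.594&1.768&1.414\\
\bottomrule
\end{tabular}
\caption{\label{tab:const}
Limiting values of cost divided by $2^{k/2}$. The first three rows have
$w\ne\cd$. The last column is from Theorem~\ref{thm:main}.}
\end{table}

\citet{owen:gsi} ranks estimators by cost times the variance proxy
$\sum_{a,b}\Omega_{ab}^2$. Our estimators have exactly $2^k$ nonzero
coefficients, all $\pm1$, just as his bilinear ones do. That criterion
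therefore improves by the same factor as the cost. We make no claim
about the actual variance, which depends on fourth moments of $f$.

The savings are asymptotic. Lemmas~\ref{lem:regions} and~\ref{lem:thin}
first beat the constant $1.594$ at $m=8$, where the space $W$ already has
dimension $5996$. For interactions of practical size, short covering
codes remain the natural source of designs.

\section{Conclusions}\label{sec:conc}

To first order, the number of usable pairs is the only limit on the cost
of a variance component in a fixed design. Owen's bilinear estimator is
exactly optimal for a proper subset of even size and two base points.
In each of the other cases its constant can be lowered, to the value in
Theorem~\ref{thm:main}. Estimators that are not quadratic cannot lower it
further.

We have not determined the size of the $o(1)$ terms, nor the least
variance attainable for a given budget. On the coding side,
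Corollary~\ref{cor:codes} settles radius two, but says nothing about
Green's question of how the best density grows with the radius.

\end{document}
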